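\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Fill}{\operatorname{FillRad}}

\begin{document}

\title{On rigidity theorems for Perelman's entropy at a single scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Perelman's inequality $\mu(g,\tau)\le 0$ holds when the Ricci flow of $g$ exists up to time $\tau$. We replace the existence of the flow by a largeness condition. Precisely, let $(M^n,g)$ be complete, with scalar curvature bounded below and a local Sobolev inequality. We prove that
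$$
\Fill(M,g)>\sqrt{8n\tau}\quad\Longrightarrow\quad \mu(g,\tau)\le 0,
$$
with equality only for Euclidean space. The threshold is optimal up to a factor of five in every dimension. Consequently the universal cover of a closed aspherical manifold has $\mu\le0$ at every scale, and equality at one scale forces the metric to be flat. Moreover, a large manifold as above with nonnegative scalar curvature is Euclidean as soon as it satisfies the sharp logarithmic Sobolev inequality at one scale. The proof continues the conjugate heat kernels past the singular time by Morse theory on a space of probability densities.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem about lower scalar curvature bounds is to find conditions under which they determine the metric; see Problem C in Gromov's list \cite{G3}. In this paper we study such a condition in terms of Perelman's entropy at one prescribed scale, which may be arbitrarily large compared with the curvature scale.

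All manifolds are connected and have dimension $n\ge3$, and $R$ denotes the scalar curvature. Following Perelman \cite{P}, put
\begin{equation}\label{W}
\W(g,u,\tau)=\int_M\left\{\tau\left(4|\nabla u|^2+Ru^2\right)-u^2\log u^2\right\}dvol-n-\frac n2\log(4\pi\tau).
\end{equation}
Let $\mu(g,\tau)$ be the infimum of \eqref{W} over compactly supported Lipschitz functions with $\int u^2\,dvol=1$. Euclidean space has $\mu\equiv0$. If $g$ is the initial metric of a complete Ricci flow with bounded curvature on $[0,\tau]$, then $\mu(g,\tau)\le0$, with equality only for $\R^n$ (cf.\ \cite{P,CTY,Wa}).

Cheng \cite{C1} localized this rigidity. He proved that an open set is flat if its entropy is nonnegative at \emph{all small} scales. He obtained the same conclusion when the total scalar curvature is nonnegative and either the Euclidean isoperimetric inequality or the small-scale Euclidean logarithmic Sobolev inequality holds. In \cite{C2} he showed that these results are infinitesimal: suitable test functions centered at $p$ satisfy $\W=-\frac16|Rm|^2(p)\tau^2+o(\tau^2)$.

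These arguments give no information once $\tau$ exceeds the first singular time. There the inequality $\mu\le0$ can fail, as it does on spheres and cylinders. In those examples, however, the whole manifold disappears under the flow before time $\tau$, and it is thin at the scale $\sqrt\tau$. Our first theorem shows that the inequality can fail only on manifolds which are thin in the sense of Gromov's filling radius (recalled in Section \ref{prelim}). We assume that for some constants $A>0$ and $K\ge0$,
\begin{equation}\label{S}
R\ge-K,\qquad \|u\|_{\frac{2n}{n-2}}^2\le A\int_M\left\{|\nabla u|^2+(R+K+1)u^2\right\}dvol\quad\text{for all }u\in C_c^\infty(M).
\end{equation}
This holds on closed manifolds and on their Riemannian covers. More generally, it holds on complete manifolds for which the Ricci curvature is bounded below and the volumes of unit balls are bounded away from zero (cf.\ \cite{He}). The constants $A$ and $K$ do not enter the conclusions.

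\begin{thm}\label{main}
Let $(M^n,g)$ be a complete manifold satisfying \eqref{S}, and let $\tau>0$. Suppose that
\begin{equation}\label{large}
\Fill(M,g)>\sqrt{8n\tau}.
\end{equation}
Then $\mu(g,\tau)\le0$. Equality holds if and only if $(M,g)$ is isometric to $\R^n$.
\end{thm}

\begin{rem}
The right side of \eqref{large} cannot be divided by $5$ in any dimension. Take the unit sphere and $\tau=\frac1{n-1}$. The constant function is a minimizer by the logarithmic Sobolev inequality on $\mathbb S^n$, so
$$
\mu=\log\Big(|\mathbb S^n|\big(\tfrac{n-1}{4\pi}\big)^{n/2}\Big)>0.
$$
On the other hand $\Fill(\mathbb S^n)>\frac\pi4$ by \cite{K}, and $\sqrt{8n\tau}\le\sqrt{12}<\frac{5\pi}4$.
\end{rem}

For closed manifolds, largeness can be a consequence of topology alone. We then get Perelman's inequality at all scales, exactly as if every Ricci flow on the manifold were immortal.

\begin{thm}\label{aspherical}
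Let $g$ be any metric on a closed manifold $M^n$.

(i) If $M$ is aspherical, then its universal cover satisfies $\mu(\tilde g,\tau)\le0$ for every $\tau>0$. Equality holds for some $\tau$ if and only if $g$ is flat.

(ii) If $M$ is aspherical or enlargeable, then $\mu(g,\tau)\le0$ for every $\tau>0$.
\end{thm}

Bakry, Concordet and Ledoux \cite{BCL} and Ni \cite{Ni} proved that the sharp Euclidean logarithmic Sobolev inequality characterizes $\R^n$ among complete manifolds with nonnegative Ricci curvature. Cheng's version for scalar curvature uses the inequality as $\tau\to0$. For large manifolds one value of $\tau$ is enough.

\begin{thm}\label{LSI}
Let $(M^n,g)$ be a complete manifold with $R\ge0$ satisfying \eqref{S}. Suppose that for one number $\tau>0$ satisfying \eqref{large} we have
\begin{equation}\label{lsi}
\int_M u^2\log u^2\,dvol\le4\tau\int_M|\nabla u|^2\,dvol-n-\frac n2\log(4\pi\tau)
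\end{equation}
for all $u\in C_c^\infty(M)$ with $\int u^2\,dvol=1$. Then $(M,g)$ is isometric to $\R^n$.
\end{thm}

\begin{rem}
Llarull's theorem \cite{L} has no direct analogue on $\R^n$, because there are metrics $g\ge g_{\R^n}$ with $R>0$ (see the discussion in \cite{C1}). Every metric $g\ge g_{\R^n}$ has infinite filling radius. Hence, under \eqref{S}, the conditions $g\ge g_{\R^n}$ and $R\ge0$ together with \eqref{lsi} at any single scale imply that $g$ is flat. No asymptotic condition is needed. Some largeness assumption is necessary: for $n\ge4$, the product of $\mathbb H^{n-2}$ with a small $2$-sphere has $R>0$, and its spectral gap gives \eqref{lsi} for all large $\tau$.
\end{rem}

The theorems above come from a statement about arbitrary closed manifolds $(N,g)$. For a smooth positive probability density $p$ on $N$, write
$$
\F(p)=\int_N\Big(\frac{|\nabla p|^2}{p}+Rp\Big)dvol,\qquad \Hh(p)=-\int_Np\log p\,dvol,
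$$
so that $\W(g,\sqrt p,\tau)=\tau\F(p)+\Hh(p)-n-\frac n2\log(4\pi\tau)$. For a probability measure $m$ put
$$
D(m)=\iint d(y,y')\,dm(y)\,dm(y').
$$
Let $\Pp_r(N,g)$ be the space of probability measures with $D(m)<r$, with the weak topology. Let $\delta:N\to\Pp_r(N,g)$ send a point to its Dirac mass. Homology is taken with coefficients in $\mathbb Z_2$, or in $\mathbb Z$ for oriented manifolds; all results hold for either choice.

\begin{thm}\label{cycle}
Let $(N^n,g)$ be closed, and let $\tau>0$, $r>\sqrt{8n\tau}$ and $\epsilon>0$. Then $\delta_*[N]\in H_n(\Pp_r(N,g))$ is represented by a cycle consisting of smooth positive densities $p$ with
\begin{equation}\label{good}
\F(p)\le\frac n{2\tau}+\epsilon,\qquad \Hh(p)\le\frac n2\log(4\pi e\tau)+\epsilon .
\end{equation}
\end{thm}

With $\epsilon=0$, these are the bounds satisfied by the conjugate heat kernels of a Ricci flow which exists up to time $\tau$. Theorem \ref{cycle} provides such a family whether or not the flow exists. The family may be empty if $\delta_*[N]=0$.

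We now mention related work. Shi \cite{Sh} proved a single-scale rigidity theorem in dimension three: an asymptotically flat manifold with $R\ge0$ whose isoperimetric profile is Euclidean at one volume is flat. Wang and Zhu \cite{WZ} bounded the bottom of the spectrum of large spin manifolds in terms of scalar curvature. Their estimate is linear, and corresponds to the regime $\tau\to\infty$.

If $R\ge\kappa>0$ and \eqref{S} holds, then $\mu(g,\tau)\to+\infty$ as $\tau\to\infty$. So Theorem \ref{aspherical} contains the fact that closed aspherical or enlargeable manifolds have no metric of positive scalar curvature. That fact is not new. See \cite{SY,GL,BZ} for the enlargeable case, \cite{CL,G4} for aspherical manifolds of dimensions four and five, and \cite{O1} for aspherical manifolds of all dimensions. Our proof does not use these results, nor does it use spinors or minimal hypersurfaces.

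Several ingredients have antecedents. Maps into probability measures were used by Besson, Courtois and Gallot \cite{BCG}. Their energy and entropy are combined with graph deformations of the metric in \cite{O2}. The variance computation in Section \ref{proofcycle} is familiar from Eldan's stochastic localization \cite{E}. The differential inequality \eqref{sub} is a barrier condition of the kind used by Ambrosio and Soner \cite{AS} for mean curvature flow in higher codimension. The topological step is a version of the Andreotti--Frankel argument \cite{AF}; compare \cite{Sha}. We do not know whether \eqref{S} can be dropped, or whether \eqref{lsi} can be replaced by the isoperimetric inequality at one volume.

The paper is organized as follows. Section \ref{prelim} collects the known results which we use. In Section \ref{proofcycle} we prove Theorem \ref{cycle}. In Section \ref{complete} we pass to complete manifolds and prove the inequality in Theorem \ref{main}. In Section \ref{rigid} we treat the case of equality and prove Theorems \ref{aspherical} and \ref{LSI}.

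\section{Preliminaries}\label{prelim}

We omit the volume element when it is clear. For a probability density $p$ and a function $f$, write
$$
\Var_p(f)=\int f^2p-\Big(\int fp\Big)^2,\qquad e_p(f)=\int|\nabla f|^2p .
$$
We need the Ricci flow only for a short time, and only on closed manifolds.

\begin{thm}[\cite{P,HN}]\label{kernel}
Let $g(t)$, $0\le t\le t_0$, be a Ricci flow on a closed manifold $N^n$ with $g(0)=g$. Let $p_x$ be the conjugate heat kernel centered at $(x,t_0)$, evaluated at time $0$. With respect to $g$,
$$
\F(p_x)\le\frac n{2t_0},\qquad \Hh(p_x)\le\frac n2\log(4\pi et_0),\qquad \Var_{p_x}(f)\le2t_0\,e_{p_x}(f)
$$
for all $f\in W^{1,2}(N)$.
\end{thm}

The first inequality follows from Perelman's $\frac d{dt}\F\ge\frac2n\F^2$. The second follows from the first and $\frac d{dt}\Hh=-\F$. The third is the Poincar\'e inequality of Hein and Naber \cite[Theorem 1.10]{HN}. The map $x\mapsto p_x$ is continuous into $C^\infty(N)$, and $\max_x\int d(x,\cdot)\,p_x\to0$ as $t_0\to0$.

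For the case of equality we use the following result of Yokota; see also Carrillo and Ni \cite{CN}.

\begin{thm}[\cite{Y1,Y2}]\label{yokota}
Let $(M^n,g)$ be complete. Suppose that $Rc+\nabla^2f=\frac1{2\tau}g$ and $\tau(R+|\nabla f|^2)=f$. If $\int(4\pi\tau)^{-n/2}e^{-f}=1$, then $(M,g)$ is isometric to $\R^n$.
\end{thm}

Next we recall the filling radius \cite{G1,G2}. Let $M$ be complete, fix $x_0\in M$, and write $\rho=d(x_0,\cdot)$ and $B_k=\{\rho<k\}$. The map $\iota(x)=d(x,\cdot)-d(x_0,\cdot)$ embeds $M$ isometrically in the Banach space $C_b(M)$, and $\|\iota(x)\|=\rho(x)$. Let $U_r$ be the open $r$-neighborhood of $\iota(M)$, and let $U_r^L=\{v\in U_r:\|v\|>L\}$. The fundamental class in $H_n(M,\{\rho>L\})$ has an image
$$
[M]_{r,L}\in H_n(U_r,U_r^L).
$$
We define $\Fill(M,g)$ as the supremum of those $r$ for which $[M]_{r,L}\ne0$ for some $L$. For closed $M$ this is the usual definition, since $U_r^L$ is empty for large $L$.

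\begin{lem}[\cite{G1,G2}]\label{fill}
The filling radius is infinite if $M$ is the universal cover of a closed aspherical manifold, or if $M$ has a proper Lipschitz map of nonzero degree to $\R^n$. A closed enlargeable manifold has covers of arbitrarily large filling radius.
\end{lem}

\begin{proof}
In the first case $M$ is uniformly contractible. A finite chain showing that $[M]_{r,L}=0$ can be subdivided and pushed into $M$, one skeleton at a time. This can be done moving points by at most $C(r)$ and fixing the simplices which already lie in $M$. For large $L$ the resulting chain would kill the generator of $H_n(M,M\setminus\{x_0\})$.

In the second case, extend the coordinates of the map to Lipschitz functions on $C_b(M)$. For large $L$ we get a map $(U_r,U_r^L)\to(\R^n,\R^n\setminus\{0\})$ which detects $[M]_{r,L}$.

In the last case there are covers with $\epsilon$-Lipschitz maps to $\mathbb S^n\subset\R^{n+1}$ which have nonzero degree and are constant outside a compact set. Extend such a map in the same way and project radially. For $r<(2\epsilon\sqrt{n+1})^{-1}$ and large $L$, this gives a map $U_r\to\mathbb S^n$ which sends $U_r^L$ into a hemisphere and detects $[M]_{r,L}$.
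\end{proof}

Finally, if $\int u^2=1$, then Jensen's inequality gives
\begin{equation}\label{jensen}
\int u^2\log u^2\le\frac n2\log\|u\|^2_{\frac{2n}{n-2}} .
\end{equation}
Put $\E(u)=\int\{|\nabla u|^2+(R+K+1)u^2\}$. Under \eqref{S} it follows that
\begin{equation}\label{coercive}
\W(g,u,\tau)\ge\frac\tau2\,\E(u)-C(n,A,K,\tau).
\end{equation}

\section{Proof of Theorem \ref{cycle}}\label{proofcycle}

We first explain the idea. Suppose that a density has Poincar\'e constant $2t$. Regard it as the average of nearby densities, displaced in $n$ directions which are orthonormal for the Fisher metric. Such an averaging raises $\Hh$ at exactly the Euclidean rate. It lowers $\F$ at least at the Euclidean rate, by the Poincar\'e inequality. It raises the Poincar\'e constant at most at the Euclidean rate, by Bessel's inequality. No curvature term appears in these estimates, because $\int Rp$ is linear in $p$.

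Thus the three inequalities of Theorem \ref{kernel} persist as long as $n$ directions are available. Morse theory shows that a nontrivial $n$-cycle always supplies these directions. We begin with this step.

\begin{lem}\label{morse}
Let $\Phi(x,t)\ge0$ be smooth on an open subset of $\R^m\times\R$. Let $c\in(0,1)$ be a regular value such that $\{\Phi\le c\}$ is compact, and let $T\in\R$. Assume that $\nabla_x^2\Phi$ has fewer than $n$ nonpositive eigenvalues at each point where
$$
\Phi=c,\qquad t\le T,\qquad \partial_t\Phi>0 .
$$
Then every $n$-cycle in $Y=\{\Phi<c\}$ is homologous in $Y$ to a cycle in $Y\cap\{t>T\}$.
\end{lem}

\begin{proof}
For $a>0$ consider the function $\Psi_a=-\log(c-\Phi)-at$ on $Y$. It is proper and bounded below. Since $c$ is a regular value, $|d\Psi_a|\to\infty$ at $\partial Y$. Since $c-\Phi<1$, we have $\{\Psi_a\le-aT\}\subset\{t>T\}$. At a critical point of $\Psi_a$,
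\begin{equation}\label{crit}
\nabla_x\Phi=0,\qquad \partial_t\Phi=a(c-\Phi),\qquad (c-\Phi)\nabla^2\Psi_a=\nabla^2\Phi+a\,\partial_t\Phi\,dt^2 .
\end{equation}

We claim that, for large $a$, the Hessian of $\Psi_a$ has fewer than $n$ nonpositive eigenvalues at every critical point with $\Psi_a\ge-aT-1$. Suppose that this fails at points $z_a$, for a sequence $a\to\infty$. We may assume that $z_a\to z$. By \eqref{crit}, $\Phi(z)=c$, $\nabla_x\Phi(z)=0$ and $\partial_t\Phi(z)\ge0$. As $c$ is regular, $\partial_t\Phi(z)>0$. Hence $-\log(c-\Phi(z_a))=\log a+O(1)$, and the lower bound for $\Psi_a(z_a)$ gives $t(z)\le T$.

By assumption, $\nabla_x^2\Phi(z)$ is positive definite on a subspace $V\subset\R^m$ of codimension less than $n$. The coefficient of $dt^2$ in \eqref{crit} tends to $+\infty$, while $\nabla^2\Phi(z_a)\to\nabla^2\Phi(z)$. So $\nabla^2\Psi_a(z_a)$ is positive definite on $V\oplus\R$ for large $a$. This contradiction proves the claim.

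Fix such an $a$. Adding a small generic linear function to $\Psi_a$ gives a proper Morse function $\Psi$ with $|\Psi-\Psi_a|<\frac14$. Its critical points are close to those of $\Psi_a$, so those with $\Psi\ge-aT-\frac12$ have index less than $n$. Choose a regular value $c'\in(-aT-\frac12,-aT-\frac14)$. Up to homotopy, $Y$ is obtained from $\{\Psi\le c'\}$ by attaching cells of dimension less than $n$ (cf.\ \cite{Mi}). Thus $H_n(\{\Psi\le c'\})\to H_n(Y)$ is onto. Since $\{\Psi\le c'\}\subset\{t>T\}$, the lemma follows.
\end{proof}

Let $p$ be a smooth positive probability density on $N$. We call smooth functions $v_1,\dots,v_n$ a \emph{frame at $p$} if
$$
\int v_i=0,\qquad \int\frac{v_iv_j}p=\delta_{ij}.
$$
Given a frame and a functional $G$ of $p$, write
$$
\A G=\sum_{i=1}^n\frac{d^2}{ds^2}\Big|_{s=0}G(p+sv_i).
$$

\begin{lem}\label{hessians}
For every frame at $p$ and every fixed $f\in W^{1,2}(N)$,
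\begin{align}
\A\F&=2\sum_i e_p(v_i/p),\label{h1}\\
\A\Hh&=-n,\label{h2}\\
\A\Var_p(f)&\ge-2\Var_p(f),\label{h3}\\
\A D&\ge-2\Big(n\max_y\Var_p\big(d(y,\cdot)\big)\Big)^{1/2}.\label{h4}
\end{align}
\end{lem}

\begin{proof}
At $s=0$ we have
$$
\frac{d^2}{ds^2}\frac{|\nabla p+s\nabla v|^2}{p+sv}=2p\Big|\nabla\frac vp\Big|^2,\qquad \frac{d^2}{ds^2}(p+sv)\log(p+sv)=\frac{v^2}p .
$$
This gives \eqref{h1} and \eqref{h2}. The functions $v_i/p$ are orthonormal in $L^2(p)$ and orthogonal to the constants. So Bessel's inequality gives
\begin{equation}\label{bessel}
\sum_i\Big(\int fv_i\Big)^2\le\Var_p(f).
\end{equation}
Since $\A\Var_p(f)=-2\sum_i(\int fv_i)^2$, we obtain \eqref{h3}. Finally put $a_i(y)=\int d(y,\cdot)v_i$. Then $\A D=2\sum_i\int a_iv_i$, and
$$
\Big|\sum_i\int a_iv_i\Big|\le\Big(\int\sum_ia_i^2\,p\Big)^{1/2}\Big(\sum_i\int\frac{v_i^2}p\Big)^{1/2}.
$$
The last factor equals $\sqrt n$, and $\sum_ia_i(y)^2\le\Var_p(d(y,\cdot))$ by \eqref{bessel}. This proves \eqref{h4}.
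\end{proof}

\begin{proof}[Proof of Theorem \ref{cycle}]
Fix $\eta\in(0,\epsilon)$ so small that
\begin{equation}\label{eta}
\sqrt{8n(1+\eta)(\tau+\eta)}+\eta<r,\qquad \frac n2\log\frac{\tau+\eta}\tau<\epsilon .
\end{equation}

\emph{Step 1: an initial cycle in a finite dimensional space.}
Take $t_0<\tau$ so small that the Ricci flow of $g$ exists on $[0,t_0]$ and the kernels of Theorem \ref{kernel} satisfy $\int d(x,\cdot)p_x<\eta/2$. Choose $b\in(1,1+\eta)$ so close to $1$ that
$$
t_1:=bt_0<\tau,\qquad \frac n{2t_0}<\frac n{2bt_1}+\eta .
$$
Let $E$ be the span of finitely many eigenspaces of the Laplacian, including the constants, and let $q_x$ be the $L^2$-projection of $p_x$ to $E$. As $E$ grows to include all eigenspaces, $q_x\to p_x$ in $C^1$, uniformly in $x$.

If $\theta^{-1}\le q_x/p_x\le\theta$, then the Poincar\'e constant of $q_x$ is at most $2\theta^2t_0$. Hence we can fix $E$ so that each $q_x$ is a positive probability density with
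\begin{equation}\label{initial}
\begin{gathered}
\F(q_x)<\frac n{2bt_1}+\eta,\qquad \Hh(q_x)<\frac n2\log(4\pi et_1),\qquad \int d(x,\cdot)q_x<\frac\eta2,\\
\Var_{q_x}(f)<2t_1\,e_{q_x}(f)\quad\text{for all nonconstant }f\in W^{1,2}(N).
\end{gathered}
\end{equation}
The measures $(1-s)\delta_x+sq_x$, $0\le s\le1$, have $D<\eta<r$. So the map $x\mapsto q_x$ is homotopic to $\delta$ in $\Pp_r(N,g)$.

Let $X$ be the set of positive probability densities in $E$. It is a bounded open convex subset of an affine space parallel to $E_0=\{v\in E:\int v=0\}$. Put
$$
G_0(p)=\int p^{-n}-\max_x\int q_x^{-n}-1 .
$$
This function is convex. A smooth nonnegative function vanishes at least quadratically at a zero, so Fatou's lemma shows that $G_0\to\infty$ at $\partial X$. Thus $X_0=\{G_0\le0\}$ is compact.

\emph{Step 2: the constraints.}
The set
$$
\mathcal T=\{v/p:\ p\in X_0,\ v\in E_0,\ \|v\|_{L^2}=1\}\cup\{d(y,\cdot):y\in N\}
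$$
consists of nonconstant functions and is compact in $W^{1,2}(N)$. For the distance functions, note that their gradients all have the same $L^2$-norm, so weak convergence implies strong convergence. The quotient $\Var_p(f)/e_p(f)$ is continuous and positive on $X_0\times\mathcal T$. By uniform continuity, there is a finite set $\mathcal T_0\subset\mathcal T$ such that
\begin{equation}\label{net}
\max_{f\in\mathcal T}\frac{\Var_p(f)}{e_p(f)}\le b\max_{f\in\mathcal T_0}\frac{\Var_p(f)}{e_p(f)}\qquad\text{for all }p\in X_0 .
\end{equation}
On $X\times(0,\infty)$ consider $G_0$ together with the smooth functions
\begin{align*}
G_1&=\F(p)-\frac n{2bt}-\eta, & G_2&=\Hh(p)-\frac n2\log(4\pi et),\\
G_3&=D(p)-\sqrt{8nbt}-\eta, & G_4&=t_0-t,\\
G_f&=\Var_p(f)-2t\,e_p(f)\quad(f\in\mathcal T_0).
\end{align*}
Denote this finite family by $\{G_\alpha\}$. By \eqref{initial}, all $G_\alpha$ are negative on the compact set $\{(q_x,t_1):x\in N\}$.

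We claim that, at a point $(p,t)$ where all $G_\alpha\le0$, every frame in $E_0$ satisfies
\begin{equation}\label{sub}
\A G_\alpha\ge2t\,\partial_tG_\alpha\qquad\text{for every }\alpha .
\end{equation}
Indeed, $p\in X_0$, and \eqref{net} gives $\Var_p(f)\le2bt\,e_p(f)$ for all $f\in\mathcal T$. In particular,
$$
e_p(v_i/p)\ge\frac1{2bt},\qquad \Var_p\big(d(y,\cdot)\big)\le2bt .
$$
Since $e_p(f)$ is linear in $p$, Lemma \ref{hessians} yields
\begin{align*}
\A G_1&\ge\frac n{bt}=2t\,\partial_tG_1, & \A G_2&=-n=2t\,\partial_tG_2,\\
\A G_3&\ge-\sqrt{8nbt}=2t\,\partial_tG_3, & \A G_f&\ge-2\Var_p(f)\ge-4t\,e_p(f)=2t\,\partial_tG_f .
\end{align*}
For $G_0$ and $G_4$ the left side of \eqref{sub} is nonnegative and the right side is nonpositive. This proves the claim.

\emph{Step 3: moving the cycle to time $\tau$.}
Let $\zeta(t)\ge0$ be a smooth function which vanishes for $t\le\tau$ and equals $1$ for $t\ge\tau+\eta$. Put
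$$
\Phi(p,t)=\sum_\alpha e^{kG_\alpha(p,t)}+\zeta(t),
$$
where $k$ is so large that $\Phi(q_x,t_1)<\frac12$ for all $x$. Choose a regular value $c\in(\frac12,1)$. On $\{\Phi\le c\}$ all $G_\alpha$ are negative and $t_0<t<\tau+\eta$. Hence this set is compact.

Consider a point where $\Phi=c$, $t\le\tau$ and $\partial_t\Phi>0$. For every frame in $E_0$, \eqref{sub} and the convexity of the exponential give
$$
\A\Phi\ge k\sum_\alpha e^{kG_\alpha}\A G_\alpha\ge2t\,\partial_t\Phi>0 .
$$
Every $n$-dimensional subspace of $E_0$ is spanned by a frame. So the Hessian of $\Phi$ in the variable $p$ has fewer than $n$ nonpositive eigenvalues, and Lemma \ref{morse} applies with $T=\tau$. Thus the image of $[N]$ under $x\mapsto(q_x,t_1)$ is homologous in $Y=\{\Phi<c\}$ to a cycle on which $\tau<t<\tau+\eta$.

By $G_3<0$ and \eqref{eta}, the projection $(p,t)\mapsto p$ maps $Y$ into $\Pp_r(N,g)$. By $G_1,G_2<0$ and \eqref{eta}, the projection of the final cycle satisfies \eqref{good}.
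\end{proof}

\section{The entropy inequality on complete manifolds}\label{complete}

To apply Theorem \ref{cycle} we close up a large ball. We must do so without losing a lower bound for the entropy. As in \cite{C1}, we use a conformal change near the boundary.

\begin{lem}\label{cap}
Let $(M,g)$ be a complete noncompact manifold satisfying \eqref{S}. For every $k>0$ there is a closed manifold $(N,\hat g)$, oriented if $M$ is, with the following properties.

(i) $N$ contains $(B_k,g)$ as its ball of radius $k$ about $x_0$.

(ii) There is a $1$-Lipschitz map $\pi:N\to M$ which is the identity on $B_k$.

(iii) $\mu(\hat g,\tau)\ge-C_0$, where $C_0$ depends only on $n$, $A$, $K$ and $\tau$.
\end{lem}

\begin{proof}
Take a compact connected smooth domain $\Omega\supset B_{k+10}$. Let $N$ be its double, let $\pi:N\to\Omega$ be the folding map, and identify $\Omega$ with one half of $N$. Choose a smooth metric $\gamma$ on $N$ which equals $g$ on $B_{k+9}$.

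For a large constant $\Lambda$, choose a smooth function $\psi:N\to[\Lambda^{-1},1]$ which equals $1$ on $B_k$, equals $\Lambda^{-1}$ outside $B_{k+3}$, and satisfies $|\nabla\psi|_\gamma\le1$. Put $\phi=-\log\psi$ and $\hat g=e^{2\phi}\gamma$. Then $\phi\ge0$ and $|\nabla\phi|_{\hat g}\le1$. Property (i) is clear, and (ii) holds for large $\Lambda$.

Below, norms, gradients and integrals refer to $\hat g$, and $C$ depends only on $n$, $A$ and $K$. Write $Q(u)=\int(4|\nabla u|^2+\hat Ru^2)$. By \eqref{jensen}, property (iii) follows from
\begin{equation}\label{capsob}
\|u\|^2_{\frac{2n}{n-2}}\le C\left(Q(u)+C\|u\|_2^2\right).
\end{equation}

Suppose first that $u$ is supported outside $B_{k+3}$, where $\hat g=\Lambda^2\gamma$. On the closed manifold $(N,\gamma)$ the Sobolev inequality holds with a gradient coefficient depending only on $n$ (cf.\ \cite{He}). After scaling by a large $\Lambda$, the zero order coefficient and $|\hat R|$ are at most $1$. So \eqref{capsob} holds in this case.

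Suppose next that $u$ is supported in $B_{k+9}$. There
$$
\hat R=e^{-2\phi}R-2(n-1)\Delta_{\hat g}\phi+(n-1)(n-2)|\nabla\phi|^2 .
$$
Integrating by parts, we get
$$
Q(u)\ge\int\left\{3|\nabla u|^2+e^{-2\phi}(R+K)u^2\right\}-\left(K+4(n-1)^2\right)\|u\|_2^2 .
$$
Applying \eqref{S} to $e^{\frac{n-2}2\phi}u$, we also get
$$
\|u\|^2_{\frac{2n}{n-2}}\le A\int\Big\{\Big|\nabla u+\frac{n-2}2u\nabla\phi\Big|^2+e^{-2\phi}(R+K+1)u^2\Big\}.
$$
These two inequalities imply \eqref{capsob}.

For general $u$, take Lipschitz functions $\chi_1,\chi_2$ supported in these two regions, with $\chi_1^2+\chi_2^2=1$ and $|\nabla\chi_i|\le1$. Then $Q(\chi_1u)+Q(\chi_2u)\le Q(u)+8\|u\|_2^2$, and \eqref{capsob} follows.
\end{proof}

For the case of equality we need test functions for all nearby metrics, and we need them not to escape to infinity. We continue to write $\rho=d_g(x_0,\cdot)$.

\begin{prop}\label{test}
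Under the hypotheses of Theorem \ref{main} there are $\lambda>1$ and $L_1>0$ with the following property. Let $g'$ be a metric which equals $g$ outside a compact set and satisfies $g\le\lambda^2g'$. Then for every $\epsilon>0$ there is a compactly supported Lipschitz function $u\ge0$ such that
$$
\int u^2\,dvol_{g'}=1,\qquad \W(g',u,\tau)\le\epsilon,\qquad \int\rho\,u^2\,dvol_{g'}\le L_1 .
$$
In particular, $\mu(g,\tau)\le0$.
\end{prop}

\begin{proof}
Choose $r>\sqrt{8n\tau}$ and $L$ with $[M]_{r,L}\ne0$. Choose $\lambda>1$ with $r/\lambda>\sqrt{8n\tau}$, and put $L_1=2(L+2r)$. Let $k>L+4r$ be so large that $g'=g$ outside a compact subset of $B_k$.

If $M$ is noncompact, let $(N,\hat g)$ and $\pi$ be given by Lemma \ref{cap} for the ball $B_{3k}$. If $M$ is closed, take $(N,\hat g)=(M,g)$ and $\pi=\mathrm{id}$. Let $\hat g'$ be equal to $g'$ on $B_k$ and to $\hat g$ elsewhere. Write $\hat d$ for the distance of $\hat g$, and put
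$$
\hat\rho=\hat d(x_0,\cdot),\qquad \Pp=\Pp_r(N,\hat g),\qquad \ell(m)=\int\hat\rho\,dm .
$$

\emph{Step 1: a good density near $x_0$.}
The open sets
$$
\Pp'=\{m\in\Pp:\ell(m)<L+3r\},\qquad \Pp''=\{m\in\Pp:\ell(m)>L+2r\}
$$
cover $\Pp$. Define a continuous map $\beta:\Pp'\to C_b(M)$ by $\beta(m)=\int\iota(\pi(y))\,dm(y)$.

Given $m\in\Pp'$, choose $y\in N$ with $\int\hat d(y,\cdot)\,dm\le D(m)<r$. Since $\iota\circ\pi$ and $\hat\rho$ are $1$-Lipschitz,
$$
\|\beta(m)-\iota(\pi(y))\|<r,\qquad |\ell(m)-\hat\rho(y)|<r .
$$
Thus $\beta(m)\in U_r$ and $y\in B_k$. Therefore $\|\iota(\pi(y))\|=\hat\rho(y)$, and $\|\beta(m)\|>\ell(m)-2r$. Hence $\beta$ maps the pair $(\Pp',\Pp'\cap\Pp'')$ to $(U_r,U_r^L)$. By excision we obtain a homomorphism
$$
H_n(\Pp)\longrightarrow H_n(\Pp,\Pp'')\cong H_n(\Pp',\Pp'\cap\Pp'')\xrightarrow{\ \beta_*\ }H_n(U_r,U_r^L).
$$
Since $\beta\circ\delta=\iota$ on $B_{L+3r}$, it sends $\delta_*[N]$ to $[M]_{r,L}\ne0$. So $\delta_*[N]$ has no representative in $\Pp''$.

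Now $\Pp_{r/\lambda}(N,\hat g')\subset\Pp$. Theorem \ref{cycle}, applied to $\hat g'$, therefore gives a smooth positive function $w$ on $N$ with
\begin{equation}\label{w}
\int w^2\,dvol_{\hat g'}=1,\qquad \W(\hat g',w,\tau)\le\frac\epsilon2,\qquad \int\hat\rho\,w^2\,dvol_{\hat g'}\le\frac{L_1}2 .
\end{equation}
If $M$ is closed, this finishes the proof.

\emph{Step 2: cutting off.}
All integrals in this step refer to $\hat g'$. Choose nonnegative Lipschitz functions with $\chi_1^2+\chi_2^2=1$ and $|\nabla\chi_i|\le2/k$, such that $\chi_1=1$ on $B_k$ and $\chi_1=0$ outside $B_{2k}$. Put
$$
m_i=\int\chi_i^2w^2,\qquad u_i=\frac{\chi_iw}{\sqrt{m_i}} .
$$
By \eqref{w}, the $w^2$-mass of $N\setminus B_k$ is at most $L_1/k$. In particular $m_2\le L_1/k$. A direct computation gives
\begin{align*}
\sum_im_i\W(\hat g',u_i,\tau)
&=\W(\hat g',w,\tau)+\sum_i\Big\{\int\left(4\tau|\nabla\chi_i|^2-\chi_i^2\log\chi_i^2\right)w^2+m_i\log m_i\Big\}\\
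&\le\frac\epsilon2+\frac{32\tau}{k^2}+\frac{L_1\log2}k .
\end{align*}
The function $u_2$ is supported where $\hat g'=\hat g$. So $\W(\hat g',u_2,\tau)\ge-C_0$, with $C_0$ independent of $k$. For large $k$ we conclude that $m_1\ge\frac12$, that $\W(\hat g',u_1,\tau)\le\epsilon$, and that $\int\hat\rho\,u_1^2\le L_1$. Since $u_1$ is compactly supported in $B_{3k}$, it is the required function on $M$.
\end{proof}

\section{Proofs of Theorems \ref{main}, \ref{aspherical} and \ref{LSI}}\label{rigid}

It remains to study the case $\mu(g,\tau)=0$. We shall use Proposition \ref{test} to show that no perturbation of $g$ increases the entropy of all minimizers at once. This forces an average of the soliton tensors of the minimizers to vanish. An integration by parts then shows that almost every one of these tensors vanishes.

\begin{proof}[Proof of Theorem \ref{main}]
The inequality is contained in Proposition \ref{test}, and $\mu\equiv0$ on $\R^n$. Assume that $\mu(g,\tau)=0$, and abbreviate $\W(w)=\W(g,w,\tau)$.

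By \eqref{S}, $\W(w)\in(-\infty,+\infty]$ is defined for every $w\in W^{1,2}(M)$ with $\E(w)<\infty$ and $\int w^2=1$. Cutting off and using dominated convergence, we see that $\W(w)\ge0$ for all such $w$. Let $\mathcal M$ be the set of those $w\ge0$ for which $\W(w)=0$ and $\int\rho w^2\le L_1$.

\emph{Step 1: compactness.}
Suppose that $w_j\ge0$, $\int w_j^2=1$, $\int\rho w_j^2\le L_1$ and $\W(w_j)\to0$. We claim that a subsequence converges in $W^{1,2}(M)$ to an element of $\mathcal M$.

By \eqref{coercive}, $\E(w_j)$ is bounded. Because $\rho$ is proper, a subsequence converges to some $w$ weakly in $W^{1,2}$, almost everywhere, and strongly in $L^q$ for $2\le q<\frac{2n}{n-2}$. In particular $\int w^2=1$, $\int\rho w^2\le L_1$, and the integrals of the positive part of $w_j^2\log w_j^2$ converge. Up to a constant, the remaining terms of $\W$ are
$$
4\tau\int|\nabla w_j|^2,\qquad \tau\int(R+K)w_j^2,\qquad \int\left(w_j^2\log w_j^2\right)_-,
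$$
and each is lower semicontinuous. Since $\W(w)\ge0$, we get $\W(w)=0$, and each of these terms converges. The convergence of the first term proves the claim.

In particular, $\mathcal M$ is compact in $W^{1,2}(M)$. Every $w\in\mathcal M$ is a weak solution of
$$
\tau(-4\Delta w+Rw)-w\log w^2=\Big(n+\frac n2\log(4\pi\tau)\Big)w .
$$
By elliptic regularity and the local argument of Rothaus \cite{Ro}, $w$ is smooth and positive. Writing $w^2=(4\pi\tau)^{-n/2}e^{-f}$, we have
\begin{equation}\label{EL}
\tau\left(2\Delta f-|\nabla f|^2+R\right)+f-n=0 .
\end{equation}
Interior estimates and positivity show that $w\mapsto f$ is continuous from $\mathcal M$ to $C^\infty_{loc}(M)$. Put
$$
S_w=Rc+\nabla^2f-\frac1{2\tau}g .
$$
The contracted Bianchi identity and \eqref{EL} give
\begin{equation}\label{div}
\operatorname{div}(w^2S_w)=\frac{w^2}{2\tau}\,d\left\{\tau\left(2\Delta f-|\nabla f|^2+R\right)+f\right\}=0 .
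\end{equation}

\emph{Step 2: perturbing the metric.}
Let $h$ be a smooth compactly supported symmetric $2$-tensor, and put $g_s=g+sh$. Given $w$, define $w^{(s)}\ge0$ by $(w^{(s)})^2dvol_{g_s}=w^2dvol_g$.

The difference $\W(g_s,w^{(s)},\tau)-\W(w)$ is the integral over the support of $h$ of a quadratic form in $(w,\nabla w)$. The coefficients of this form are smooth, also in $s$, and vanish at $s=0$. Thus
\begin{equation}\label{expand}
\W(g_s,w^{(s)},\tau)=\W(w)+sQ_h(w)+O(s^2)\,\E(w),
\end{equation}
where $Q_h$ is a continuous quadratic form on $W^{1,2}(M)$. For $w\in\mathcal M$, Perelman's first variation formula \cite{P} reads
$$
Q_h(w)=-\tau\int\langle h,S_w\rangle w^2 .
$$

Take $s_j\downarrow0$, and apply Proposition \ref{test} to $g_{s_j}$ with $\epsilon=s_j^2$. We get $w_j\ge0$ with $\int w_j^2=1$, $\int\rho w_j^2\le L_1$ and $\W(g_{s_j},w_j^{(s_j)},\tau)\le s_j^2$. By \eqref{coercive} and \eqref{expand}, $\E(w_j)$ is bounded. Hence
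$$
0\le\W(w_j)\le-s_jQ_h(w_j)+O(s_j^2).
$$
It follows that $\W(w_j)\to0$ and $\limsup Q_h(w_j)\le0$. By Step 1 there is $w\in\mathcal M$ with $Q_h(w)\le0$.

\emph{Step 3: the soliton equation.}
As $h$ varies, the functions $Q_h$ form a linear subspace of $C(\mathcal M)$. By Step 2, $\mathcal M$ is nonempty and this subspace contains no strictly positive function. By the Hahn--Banach and Riesz theorems there is a probability measure $\nu$ on $\mathcal M$ with $\int Q_h\,d\nu=0$ for all $h$. This means that
\begin{equation}\label{average}
\int_{\mathcal M}w^2S_w\,d\nu(w)=0\qquad\text{at every point of }M .
\end{equation}
Let $\chi$ be a compactly supported Lipschitz function. The tensor $Rc-\frac1{2\tau}g$ does not depend on $w$. Hence \eqref{average} and \eqref{div} give
\begin{align*}
\int_{\mathcal M}\int_M\chi^2|S_w|^2w^2\,dvol\,d\nu
&=\int_{\mathcal M}\int_M\chi^2\langle S_w,\nabla^2f\rangle w^2\,dvol\,d\nu\\
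&=-2\int_{\mathcal M}\int_M\chi\,S_w(\nabla\chi,\nabla f)\,w^2\,dvol\,d\nu .
\end{align*}
Since $|\nabla f|^2w^2=4|\nabla w|^2$, the Cauchy--Schwarz inequality yields
$$
\int_{\mathcal M}\int_M\chi^2|S_w|^2w^2\,dvol\,d\nu\le16\,\sup|\nabla\chi|^2\,\max_{w\in\mathcal M}\int_M|\nabla w|^2 .
$$
By completeness we can let $\chi\uparrow1$ with $\sup|\nabla\chi|\to0$. Thus $S_w=0$ for some $w\in\mathcal M$.

For this $w$ we have $R+\Delta f=\frac n{2\tau}$, so \eqref{EL} becomes $\tau(R+|\nabla f|^2)=f$. Since $\int(4\pi\tau)^{-n/2}e^{-f}=1$, Theorem \ref{yokota} shows that $(M,g)$ is isometric to $\R^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{aspherical}]
Every Riemannian cover of $M$ satisfies \eqref{S}. So (i) follows from Lemma \ref{fill} and Theorem \ref{main}.

For (ii), fix $\tau$. By Lemma \ref{fill} there is a cover $(\bar M,\bar g)$ satisfying \eqref{large}, so that $\mu(\bar g,\tau)\le0$. Given a test function $\bar u$ on $\bar M$, define $u=(\sum\bar u^2)^{1/2}$ on $M$, where the sum runs over the fiber. Then $\int u^2=1$, and
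$$
|\nabla u|^2\le\sum|\nabla\bar u|^2,\qquad u^2\log u^2\ge\sum\bar u^2\log\bar u^2 .
$$
Hence $\mu(g,\tau)\le\mu(\bar g,\tau)\le0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{LSI}]
Since $R\ge0$, the inequality \eqref{lsi} gives $\mu(g,\tau)\ge0$. So equality holds in Theorem \ref{main}, and $(M,g)$ is isometric to $\R^n$.
\end{proof}

\end{document}
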